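\documentclass{article}
\usepackage[text={6.2in,7.9in},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dR}{\mathbb R}
\newcommand{\dP}{\mathbb P}
\newcommand{\dE}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{The limit shape of the support of solutions to\\ nonlinear stochastic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the asymptotic shape of the support of nonnegative solutions to
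\[
\partial_t u=\tfrac12\partial_x^2u+\sigma(u)\dot W,\qquad (t,x)\in\dR_+\times\dR,
\]
where $\dot W$ is space-time white noise and $\sigma(u)/u$ grows slowly as $u\downarrow0$. This is the regime that separates compact support from strict positivity. We prove that the noise acts as the deterministic absorption $\sigma(u)^4/(24u^3)$, where $1/24$ is the growth constant of the KPZ equation: after rescaling, the space-time support and all level sets converge to explicit nonrandom convex sets. In particular, (i) if $\sigma(u)=u^\gamma$ and $\gamma\uparrow1$, then the support multiplied by $1-\gamma$ converges to a convex body of duration $6$ and radius $\sqrt3$; and (ii) if $\sigma(u)\sim u|\log u|^\alpha$ with $\alpha>1/2$, then almost surely the edge of the support starts to move like $c_\alpha t^{(2\alpha-1)/(4\alpha-1)}$, with an explicit constant $c_\alpha$. The results hold for every nonnegative weak solution.
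\end{abstract}

\section{Introduction}

This paper concerns the stochastic heat equation
\begin{equation}\label{eq:SHE}
\begin{cases}
\partial_tu(t,x)=\frac12\partial_x^2u(t,x)+\sigma(u(t,x))\dot W(t,x),&(t,x)\in\dR_+\times\dR,\\
u(0,x)=u_0(x),&x\in\dR.
\end{cases}
\end{equation}
Here $\dot W$ is space-time white noise, $u_0\ge0$ is continuous with compact support, and $\sigma\ge0$ is continuous with $\sigma(0)=0$. The mean of $u$ solves the heat equation and is positive everywhere. Nevertheless, the noise can confine $u$ to a bounded region of space-time. Our aim is to compute that region.

For $\sigma(u)=u^\gamma$, there is a transition at $\gamma=1$. Solutions have the compact support property (CSP) when $\gamma<1$, by work of Iscoe \cite{Isc}, Shiga \cite{Shi}, Mueller and Perkins \cite{MP}, and Krylov \cite{Kry}. They are strictly positive when $\gamma\ge1$, by a theorem of Mueller \cite{Mue}. Han, Kim and Yi \cite{HKY24} looked inside this transition. For coefficients such as $\sigma(u)\sim u|\log u|^\alpha$, they proved strict positivity when $\alpha<1/4$ and CSP when $\alpha>5/2$. Chen, Huang and Tao \cite{CHT} relaxed the hypotheses for positivity. CSP for colored noise and instantaneous shrinking of the support are treated in \cite{HKY23,HKY26}. These theorems tell us whether the support is compact, but they do not locate it. Sharp quantitative results are available for $\gamma=1/2$, where $u$ is the density of super-Brownian motion \cite{Isc,DIP}, and they rest on the branching property. This leaves the following questions:
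\begin{itemize}
\item Where is the support, and how fast does it move? How does it invade all of space-time as $\gamma\uparrow1$? Is there a deterministic equation that predicts the answers?
\end{itemize}

The last question comes from the analogy, which guides \cite{HKY24,HKY26}, with the absorption equation
\begin{equation}\label{eq:HE}
\partial_tu=\tfrac12\partial_x^2u-f(u).
\end{equation}
In the theory of Kalashnikov \cite{Kal} and of Evans and Knerr \cite{EK}, the lifetime and the range of a solution of \eqref{eq:HE} are governed by the integrals $\int_0du/f(u)$ and $\int_0du/\sqrt{uf(u)}$. We show that near the transition the analogy is exact, constants included, provided that one takes
\begin{equation}\label{eq:effective}
f(u)=\frac{\sigma(u)^4}{24\,u^3}.
\end{equation}
To the best of our knowledge, this gives the first shape theorem for the support of a solution to \eqref{eq:SHE}.

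To cover several limits at once, we work with a family of equations indexed by a large real parameter $n$.

\begin{assumption}\label{ass}
For each $n$, the function $\sigma_n:\dR_+\to\dR_+$ is continuous with $\sigma_n(0)=0$, and $u_{0,n}\ge0$ is continuous. Put
\[
G_n(\phi):=\frac{\sigma_n(e^{-n\phi})}{e^{-n\phi}},\qquad\phi\in\dR.
\]
There is a constant $K\ge1$ such that the following hold.
\begin{itemize}
\item[(a)] Each $G_n$ is nondecreasing, and $G_n$ converges pointwise to a continuous function $G$. Either $G(0)>0$ or $\int_0^1G(\phi)^{-4}d\phi=\infty$.
\item[(b)] $G_n(\phi)\le Ke^{K\phi_+}$ for all $\phi$, and $G_n(\phi)\ge G(\phi)/K$ for $\phi\ge1$.
\item[(c)] For every $\rho>0$ and all large $n$, we have $u_{0,n}\le e^{\rho n}$, $\supp u_{0,n}\subset[-n^K,\rho n]$, and $\int_{-\rho n}^{\rho n}u_{0,n}\,dx\ge e^{-\rho n}$.
\end{itemize}
\end{assumption}

Set $V:=G^4/24$. For $\phi\in(0,\infty]$ and $c\in\dR$, define, with the convention $1/0=\infty$,
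\begin{equation}\label{eq:TL}
T_\phi:=\int_0^\phi\frac{d\psi}{V(\psi)},\qquad
L_\phi(c):=\int_0^\phi\frac{d\psi}{c+\sqrt{c^2+2V(\psi)}},
\end{equation}
and the closed convex set
\begin{equation}\label{eq:shape}
\cS_\phi:=\Big\{(t,x)\in\dR^2:\ 0\le t\le T_\phi,\ \ |x|\le\inf_{c\in\dR}\big(ct+L_\phi(c)\big)\Big\}.
\end{equation}
We say that events hold \emph{with high probability} if, for some $c_0>0$ and all large $n$, their probabilities are at least $1-e^{-c_0n}$.

\begin{theorem}[\bf Limit shape]\label{thm:main}
Suppose Assumption \ref{ass} holds, and let $u_n$ be any nonnegative weak solution of \eqref{eq:SHE} with data $(\sigma_n,u_{0,n})$. Let $\phi\in(0,\infty]$.
\begin{itemize}
\item[(i)] If $A$ is a compact subset of the interior of $\cS_\phi$, then with high probability
\[
u_n(nt,nx)>e^{-n\phi}\quad\text{for all }(t,x)\in A.
\]
\item[(ii)] Let $T,\delta>0$. Let $B$ be the set of $(t,x)\in[0,T]\times\dR$ such that either $t\ge T_\phi+\delta$, or $x\ge0$ and $\operatorname{dist}((t,x),\cS_\phi)\ge\delta$. Then with high probability
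\[
u_n(nt,nx)\le e^{-n\phi}\quad\text{for all }(t,x)\in B.
\]
\end{itemize}
\end{theorem}

The case $\phi=\infty$ describes the support itself: the solution has no zeros inside $\cS_\infty$ and vanishes identically outside it. The restriction $x\ge0$ in (ii) is there because (c) allows the initial data to extend far to the left. If they do not, the theorem applies to the reflected solution as well.

Our first application describes the transition at $\gamma=1$.

\begin{theorem}[\bf The support as $\gamma\uparrow1$]\label{thm:power}
Let $u_0\ge0$ be continuous, compactly supported and not identically zero. Let $u_\gamma$ be any nonnegative weak solution of \eqref{eq:SHE} with $\sigma(u)=u^\gamma$, and let $\Sigma_\gamma\subset\dR_+\times\dR$ be its closed support. As $\gamma\uparrow1$, the set $(1-\gamma)\Sigma_\gamma$ converges in probability, in the Hausdorff metric, to
\[
\cS=\Big\{(t,x):\ 0\le t\le6,\ \ |x|\le\frac{\sqrt3}{2}\inf_{\theta\in\dR}\Big[\cosh\theta+\frac{\theta}{\sinh\theta}+\Big(\frac t3-1\Big)\sinh\theta\Big]\Big\}.
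\]
In particular, the extinction time is asymptotic to $6/(1-\gamma)$, and the largest distance reached by the support is asymptotic to $\sqrt3/(1-\gamma)$, both in probability. If $A$ is a compact subset of the interior of $\cS$, then $u_\gamma>0$ on $(1-\gamma)^{-1}A$ with probability tending to one.
\end{theorem}

The second application is to a fixed coefficient of the type studied in \cite{HKY24}. Write
\[
R(t):=\sup\{x:u(t,x)>0\},\qquad\zeta:=\inf\{t:u(t,\cdot)\equiv0\}.
\]

\begin{theorem}[\bf Exact laws for the edge and the lifetime]\label{thm:log}
Let $\alpha>1/2$. Suppose that $\sigma(u)/u$ is nonincreasing on $(0,\infty)$ and that $\sigma(u)\sim u|\log u|^\alpha$ as $u\downarrow0$. Let $u_0\ge0$ be continuous with compact support in $(-\infty,0]$, and assume that
\begin{equation}\label{eq:edge}
\lim_{r\downarrow0}\ r^{1/(2\alpha-1)}\log\int_{-r}^0u_0(x)\,dx=0.
\end{equation}
\begin{itemize}
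\item[(i)] Put $\beta=(2\alpha-1)/(4\alpha-1)$. Every nonnegative weak solution of \eqref{eq:SHE} satisfies, almost surely,
\[
\lim_{t\downarrow0}\frac{R(t)}{t^{\beta}}=c_\alpha:=\beta^{-\beta}\bigg[\frac{12^{1/(4\alpha)}}{4\alpha}\,\mathrm B\Big(\frac1{4\alpha},\frac12-\frac1{4\alpha}\Big)\bigg]^{1-\beta},
\]
where $\mathrm B$ is the Beta function.
\item[(ii)] For any nonnegative weak solutions with initial data $\varepsilon u_0$, we have, in probability as $\varepsilon\downarrow0$,
\[
\zeta\sim24\int_0^\varepsilon\frac{u^3}{\sigma(u)^4}\,du,\qquad
\sup_{t\ge0}R(t)\sim\sqrt{12}\int_0^\varepsilon\frac{u}{\sigma(u)^2}\,du.
\]
\end{itemize}
\end{theorem}

Condition \eqref{eq:edge} holds, for instance, if $u_0$ vanishes like a power of $|x|$ at the origin.

\begin{remark}
The two quantities in Theorem \ref{thm:log} (ii) are $\int_0^\varepsilon du/f$ and $\int_0^\varepsilon du/\sqrt{2uf}$, with $f$ as in \eqref{eq:effective}. For $\sigma(u)=u^\gamma$ and $\varepsilon=1$, the same integrals equal $6/(1-\gamma)$ and $\sqrt3/(1-\gamma)$. A heuristic argument in \cite{HKY24} singles out the series $\sum_k(e^{-k}/\sigma(e^{-k}))^2$, which is the discrete form of the second integral. Theorem \ref{thm:log} shows that this integral, times $\sqrt{12}$, is the distance that the support travels.
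\end{remark}

\begin{remark}
The whole shape is predicted by \eqref{eq:HE} and \eqref{eq:effective}. Substituting $u(nt,nx)=e^{-n\Phi(t,x)}$ there and formally letting $n\to\infty$ gives the Hamilton--Jacobi equation
\begin{equation}\label{eq:HJ}
\partial_t\Phi+\tfrac12(\partial_x\Phi)^2=V(\Phi).
\end{equation}
The lines $x=ct+L_\phi(c)$ are the level lines of the traveling wave of \eqref{eq:HJ} with speed $c$, and $\cS_\phi$ is cut out by all these waves. The boundary of the support corresponds to the set where $\Phi$ blows up.
\end{remark}

\subsection*{Proof ideas}

Where $u$ is close to $e^{-n\phi}$, equation \eqref{eq:SHE} resembles the linear equation with coefficient $\lambda u$, where $\lambda=G(\phi)$. The fundamental solution of the linear equation typically has size $\exp(-x^2/2t-\lambda^4t/24)$. Thus, while $\log u$ drops by one unit, mass can reach exactly the ellipse $x^2/2t+V(\phi)t\le1$. The set $\cS_\phi$ is the Minkowski integral of these ellipses over the levels from $0$ to $\phi$.

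There is no pathwise comparison between equations with different noise coefficients. We instead pair $u$ with an independent solution of the linear equation, run backward in time (Lemma \ref{lem:dual}). This is a variant of the duality method used by Mytnik \cite{Myt}, and it is related to the comparison of convex functionals in \cite{CFG,JKM}. It applies to any weak solution, and its error term is explicit. For part (i) of Theorem \ref{thm:main}, we use it to carry mass through a finite chain of ellipses. For part (ii), finitely many steps cannot suffice, because we must show that $u$ is exactly zero. There we push $u$ below a traveling wave of \eqref{eq:HJ} one level at a time, with failure probabilities that are summable over all levels.

The constant $1/24$ enters through known results on the KPZ equation \cite{ACQ,CG,DT}. Fractional moments were used to prove dissipation for \eqref{eq:SHE} with Lipschitz $\sigma$ in \cite{CCKK,KKMS}. The logarithmic scaling is the one introduced for reaction--diffusion fronts in \cite{Fre,ES}.

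Section \ref{sec:prelim} contains the estimates for the linear equation and the duality inequality. The two parts of Theorem \ref{thm:main} are proved in Sections \ref{sec:lower} and \ref{sec:upper}. Theorems \ref{thm:power} and \ref{thm:log} are deduced in Section \ref{sec:appl}.

\subsection*{Notation}

We write $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$ and $q_t=p_{t/n}$. The integral of $f$ against a function or measure $g$ is $\langle f,g\rangle$. The space $C_{tem}$ consists of the continuous $f$ with $\sup_x|f(x)|e^{-a|x|}<\infty$ for all $a>0$. Constants $C,c_0,c_1,\dots$ are positive and do not depend on $n$, and $C$ may change between lines. The letter $c$ is reserved for wave speeds. We always take $n\ge2K$.

\section{Preliminaries}\label{sec:prelim}

\begin{definition}
A nonnegative weak solution of \eqref{eq:SHE} is an adapted process $u\ge0$ with paths in $C(\dR_+;C_{tem})$, defined on a space with a right-continuous complete filtration $(\mathcal F_t)$ and an $(\mathcal F_t)$-white noise $W$, such that for all $\varphi\in C_c^\infty(\dR)$ and $t\ge0$,
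\[
\langle u_t,\varphi\rangle=\langle u_0,\varphi\rangle+\frac12\int_0^t\langle u_s,\varphi''\rangle\,ds+\int_0^t\!\!\int_\dR\sigma(u(s,x))\varphi(x)\,W(ds\,dx).
\]
\end{definition}

If $\sigma$ has linear growth, such solutions exist and satisfy the mild form of the equation \cite{Shi}. Until Section \ref{sec:appl}, we suppose that Assumption \ref{ass} holds. We abbreviate $\sigma=\sigma_n$ and put $v_t(x)=v(t,x):=u_n(nt,nx)$. Then, for another white noise that we still call $W$,
\begin{equation}\label{eq:v}
\partial_tv=\frac1{2n}\partial_x^2v+\sigma(v)\dot W.
\end{equation}
By Assumption \ref{ass} (b),
\begin{equation}\label{eq:growth}
\sigma(u)\le K\max(u,u^{1-K/n}).
\end{equation}
The mild form gives $\dE v_t=q_t*v_0$. It also gives the usual moment bounds under linear growth (see \cite{Shi,Kho}). Namely, for $m\ge2$ and $T>0$ there is $C=C(m,K,T)$ such that, for large $n$,
\begin{equation}\label{eq:moments}
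\sup_{t\le T,\,x\in\dR}\dE v(t,x)^m\le e^{Cn},\qquad\dE|v(z)-v(z')|^m\le e^{Cn}|z-z'|^{m/4},
\end{equation}
where $z,z'$ range over a fixed compact subset of $(0,T]\times\dR$.

We will use one elementary inequality several times. For $a\ge0$ and $c\in\dR$, let $\fp(c,a):=c+\sqrt{c^2+2a}$. Since $\fp^2/2-c\fp=a$, we have
\begin{equation}\label{eq:young}
\fp(c,a)\,(x-ct)\le\frac{x^2}{2t}+at\qquad(t>0,\ x\in\dR),
\end{equation}
with equality when $x=\fp(c,a)t$.

\subsection{The linear equation}

For $\lambda\ge0$, let $Z_t(x,y)\ge0$ solve
\begin{equation}\label{eq:PAM}
\partial_tZ=\frac1{2n}\partial_y^2Z+\lambda Z\dot W',\qquad Z_0(x,\cdot)=\delta_x,
\end{equation}
where the white noise $W'$ is independent of $\bigvee_t\mathcal F_t$. Let $\cZ(s,y)$ be the solution for $n=\lambda=1$ and $x=0$, and put $\Xi_s:=\cZ(s,0)/p_s(0)$ and $\Xi_0:=1$. We use the Chapman--Kolmogorov property of these fundamental solutions \cite{AKQ}, together with the following known facts.
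\begin{itemize}
\item[(P1)] The law of $\cZ(s,y)/p_s(y)$ does not depend on $y$ \cite{ACQ}. By scaling, $Z_t(x,y)$ has the law of $q_t(x-y)\,\Xi_{n\lambda^4t}$.
\item[(P2)] $\dE\,\Xi_s=1$ and $\dE\,\Xi_s^2\le Ce^s$ \cite{BC}.
\item[(P3)] For every $\nu>0$, we have $s^{-1}\log\dE\,\Xi_s^\nu\to(\nu^3-\nu)/24$ as $s\to\infty$ \cite{DT}.
\item[(P4)] There are $c_0,s_0>0$ such that $\dP\big(\log\cZ(s,0)+s/24\le-ys^{1/3}\big)\le e^{-c_0y^2}$ for all $s,y\ge s_0$. This is a weak form of \cite[Theorem 1.1]{CG}.
\end{itemize}

\begin{lemma}\label{lem:PAM}
\begin{itemize}
\item[(i)] For $m,\epsilon>0$, there is $C$ such that $\dE\,\Xi_s^{-m}\le Ce^{(1+\epsilon)ms/24}$ for all $s\ge0$.
\item[(ii)] For $\kappa\in(0,1)$, there are $\nu\in(0,1)$ and $C$ such that, for all $\lambda,h,x$,
\[
\dE\bigg(\int_\dR Z_h(x,y)\,e^{(1-\kappa)n(x-y)^2/2h}\,dy\bigg)^{\nu}\le C\exp\Big(-\nu\Big(1-\frac\kappa2\Big)\frac{n\lambda^4h}{24}\Big).
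\]
\end{itemize}
\end{lemma}

\begin{proof}
For $s\ge s_0$, (P4) gives $\dE\,\Xi_s^{-m}\le C\exp(ms/24+Cs^{2/3})$. If $\lambda'<\lambda$, write $\lambda W'=\lambda'W_1+(\lambda^2-\lambda'^2)^{1/2}W_2$ with independent white noises $W_1,W_2$. The conditional expectation of $Z$ given $W_1$ is the solution with parameter $\lambda'$. By (P1) and Jensen's inequality, $\dE\,\Xi_s^{-m}$ is therefore nondecreasing in $s$. This proves (i).

For (ii), put $s=n\lambda^4h$. By scaling, the integral has the law of $\int\cZ(s,y)e^{(1-\kappa)y^2/2s}dy$. Its mean is $\kappa^{-1/2}$, so we may assume $s\ge4/\kappa$. By (P3), we can choose $\nu$ so small that $\dE\,\Xi_s^\nu\le Ce^{-\nu(1-\kappa/4)s/24}$ for all $s$.

For $j\in\mathbb Z$, let $I_j=[j-\frac12,j+\frac12]$ and $M_j=\int_{I_j}\cZ(s,y)\,dy$. By the Chapman--Kolmogorov property, $\cZ(s+1,j)$ is at least $M_j$ times an average, over $y\in I_j$, of fundamental solutions from $(s,y)$ to $(s+1,j)$. These are independent of $\cZ(s,\cdot)$. Concavity of $r\mapsto r^\nu$ gives
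\[
\dE\cZ(s+1,j)^\nu\ge\dE M_j^\nu\cdot p_1(1/2)^\nu\,\dE\,\Xi_1^\nu.
\]
Hence $\dE M_j^\nu\le Cp_{s+1}(j)^\nu e^{-\nu(1-\kappa/4)s/24}$. Moreover, since $s\ge4/\kappa$,
\[
p_{s+1}(j)\sup_{y\in I_j}e^{(1-\kappa)y^2/2s}\le Ce^{-\kappa j^2/4s}.
\]
Summing over $j$ by subadditivity of $r\mapsto r^\nu$, we obtain the bound $C\sqrt s\,e^{-\nu(1-\kappa/4)s/24}$, which implies (ii).
\end{proof}

\subsection{A duality inequality}

\begin{lemma}\label{lem:dual}
Let $\mu$ be a compactly supported probability measure, and let $Z_r(y)=\int Z_r(x,y)\mu(dx)$. Let $F\in C^2(\dR_+)$ be nonnegative, with $F,F',F''$ bounded. For every stopping time $\tau$ and all $0\le s<t$,
\begin{align*}
\dE\big[F(\langle v_t,\mu\rangle);\,t<\tau\big]
&\le\dE\big[F(\langle v_s,Z_{t-s}\rangle);\,s<\tau\big]\\
&\quad+\frac12\int_s^t\dE\Big[F''(\langle v_r,Z_{t-r}\rangle)\,\big\langle Z_{t-r}^2,\ \sigma(v_r)^2-\lambda^2v_r^2\big\rangle;\ r<\tau\Big]dr.
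\end{align*}
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ and put $f(r,r')=F(\langle q_\varepsilon*v_r,Z_{r'}\rangle)$. Since $v$ and $Z$ are independent, It\^o's formula applies in each variable with the other one frozen. The drifts in $r$ and in $r'$ are, respectively,
\begin{align*}
A(r,r')&=\tfrac1{2n}F'\,\langle(q_\varepsilon*v_r)'',Z_{r'}\rangle+\tfrac12F''\,\langle\sigma(v_r)^2,(q_\varepsilon*Z_{r'})^2\rangle,\\
A'(r,r')&=\tfrac1{2n}F'\,\langle(q_\varepsilon*v_r)'',Z_{r'}\rangle+\tfrac{\lambda^2}2F''\,\langle(q_\varepsilon*v_r)^2,Z_{r'}^2\rangle,
\end{align*}
where $F'$ and $F''$ are evaluated at $\langle q_\varepsilon*v_r,Z_{r'}\rangle$. By \eqref{eq:moments}, (P1) and (P2), the stochastic integrals are martingales, and $A,A'$ are continuous in $L^1(\dP)$ for $r'>0$.

Let $g(r)=\dE[f(r,t-r);r<\tau]$, and take $r_1<r_2<t$. As $F\ge0$, we have $f(r_2,\cdot)\1_{r_2<\tau}\le f(r_2\wedge\tau,\cdot)\1_{r_1<\tau}$. Therefore
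\[
g(r_2)-g(r_1)\le\int_{r_1}^{r_2}\Big(\dE[A(r,t-r_2);r<\tau]-\dE[A'(r_1,t-r);r_1<\tau]\Big)dr.
\]
Sum this over a partition of $[s,t']$, where $t'<t$, and let the mesh tend to zero. The terms containing $F'$ cancel. Now let $\varepsilon\downarrow0$ and then $t'\uparrow t$. Dominated convergence applies because $\int\dE Z_r(y)^2dy=O(r^{-1/2})$ as $r\downarrow0$. Finally, $\langle v_{t'},Z_{t-t'}\rangle\to\langle v_t,\mu\rangle$ in probability and $\1_{t'<\tau}\ge\1_{t<\tau}$, which gives the stated left side.
\end{proof}

\section{Strict positivity inside the limit shape}\label{sec:lower}

This section proves Theorem \ref{thm:main} (i). We first estimate the cost of moving mass over one step, and we then decompose $\cS_\phi$ into such steps.

\subsection{Probability estimate for one step}

\begin{lemma}\label{lem:step}
Fix $T,m,\epsilon,\rho>0$ and $\phi_*\ge0$, and put $\lambda=G_n(\phi_*)$. Let $\mu$ be the uniform distribution on an interval $I$ of length $2\rho$. Let $\mu'$ be a probability measure such that $|x-y|\le D$ for all $x\in\supp\mu'$ and $y\in I$. Then, for $s\ge0$, $h\in(0,T]$ and $\theta,\theta'\in\dR$,
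\[
\dP\Big(\langle v_s,\mu\rangle\ge e^{-n\theta},\ \langle v_{s+h},\mu'\rangle\le e^{-n\theta'}\Big)\le Ce^{-nm\mathsf a}+C\sqrt n\,e^{-n\mathsf b},
\]
where $C=C(T,m,\epsilon,\rho,\phi_*,K)$ and
\[
\mathsf a:=\theta'-\theta-\frac{D^2}{2h}-(1+\epsilon)\frac{\lambda^4h}{24},\qquad\mathsf b:=2(\phi_*-\theta')-\lambda^4h.
\]
\end{lemma}

\begin{proof}
Let $E=\{\langle v_s,\mu\rangle\ge e^{-n\theta}\}$. Apply Lemma \ref{lem:dual} to the measure $\mu'$, with $F(y)=\exp(-e^{n\theta'}y)$, $\tau=\infty$ on $E$, and $\tau=s$ off $E$. The probability in question is at most $e$ times the left side of that lemma.

On $E$, the quantity $\langle v_s,Z_h\rangle$ is at least $2\rho e^{-n\theta}$ times an average of $Z_h(x,y)$ over $x\in\supp\mu'$ and $y\in I$. The averaging measure is independent of $Z$. Using $e^{-y}\le Cy^{-m}$, Jensen's inequality, (P1) and Lemma \ref{lem:PAM} (i), we get
\[
\dE[F(\langle v_s,Z_h\rangle);E]\le Ce^{-nm(\theta'-\theta)}q_h(D)^{-m}\,\dE\,\Xi_{n\lambda^4h}^{-m}\le Ce^{-nm\mathsf a}.
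\]

For $u\ge e^{-n\phi_*}$, monotonicity of $G_n$ gives $\sigma(u)\le\lambda u$. For smaller $u$, \eqref{eq:growth} gives $\sigma(u)\le Ke^{K\phi_*}e^{-n\phi_*}$. Thus $\sigma(u)^2-\lambda^2u^2\le Ce^{-2n\phi_*}$ for all $u\ge0$. Since $0\le F''\le e^{2n\theta'}$, the integral term in Lemma \ref{lem:dual} is at most
\[
Ce^{-2n(\phi_*-\theta')}\int_0^h\!\!\int_\dR\dE Z_r(y)^2\,dy\,dr\le C\sqrt n\,e^{-n\mathsf b},
\]
by (P1) and (P2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (i)}

For $a>0$, consider the ellipse $\cE(a):=\{(t,x):x^2+2at^2\le2t\}$. The interior of its dilate $\Delta\cE(a)$ is $\{t>0,\ x^2/2t+at<\Delta\}$. For large integers $J$, set
\[
\Delta=2^{-J},\qquad N=\lfloor(\phi\wedge J)/\Delta\rfloor-14,\qquad V_j=V((j+14)\Delta)+\Delta,
\]
and form the Minkowski sum $\mathcal C_J:=\sum_{j=1}^N\Delta\cE(V_j)$.

\begin{lemma}\label{lem:ellipses}
The sets $\mathcal C_J$ increase with $J$, and $\cS_\phi$ is the closure of their union. On $\cS_\phi$, the supremum of $t$ is $T_\phi$ and the supremum of $x$ is $L_\phi(0)$.
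\end{lemma}

\begin{proof}
By \eqref{eq:young}, the maximum of $\pm x-ct$ on $\cE(a)$ is $1/\fp(c,a)$. The maxima of $t$ and of $-t$ are $1/a$ and $0$. These linear forms exhaust all directions, and their maxima add under Minkowski sums. As $J\to\infty$, the step function equal to $V_j$ on $((j-1)\Delta,j\Delta]$ decreases to $V$, and $N\Delta$ increases to $\phi$. By monotone convergence, the three maxima over $\mathcal C_J$ increase to $L_\phi(c)$, $T_\phi$ and $0$. A closed convex set is determined by its support function, so the lemma follows from \eqref{eq:shape}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main} (i)}]
By compactness, it suffices to treat a small neighborhood of each interior point $(t,x)$ of $\cS_\phi$. By Lemma \ref{lem:ellipses} and convexity, $(t,x)$ lies in the interior of some $\mathcal C_J$. Fix this $J$ and put $\theta_*=(N+4)\Delta<\phi$.

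By \eqref{eq:moments} with $m=32$ and Kolmogorov's theorem, there is $C_1$ such that, with high probability,
\begin{equation}\label{eq:modulus}
|v(z)-v(z')|\le e^{C_1n}|z-z'|^{1/8}
\end{equation}
on a fixed compact neighborhood of $(t,x)$. Put $M=16(C_1+\theta_*)+2$. Choose $h_0>0$ so small that
\[
4h_0\le\Delta,\qquad2h_0K^4e^{4K(\theta_*+M)}\le\Delta,\qquad(t-h_0,x)\in\operatorname{int}\mathcal C_J,
\]
and so that the closed square $Q$ of side $h_0$ centered at $(t,x)$ lies in that neighborhood.

The interior of a Minkowski sum of convex bodies is the sum of their interiors. We can therefore write
\[
(t-h_0,x)=\sum_{j=1}^N(h_j,d_j),\qquad h_j>0,\qquad\frac{(|d_j|+2\rho)^2}{2h_j}+V_jh_j<\Delta,
\]
for some $\rho\in(0,h_0)$. Let $(t_j,x_j)$ be the partial sums, with $(t_0,x_0)=(0,0)$. Let $\mu_j$ be uniform on $[x_j-\rho,x_j+\rho]$, and put $\theta_j=(j+1)\Delta$. We claim that, with high probability,
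\begin{equation}\label{eq:chain}
\langle v_{t_j},\mu_j\rangle\ge e^{-n\theta_j}\qquad\text{for }j=0,\dots,N.
\end{equation}
For $j=0$, this follows from Assumption \ref{ass} (c). To pass from $j-1$ to $j$, use Lemma \ref{lem:step} with $m=1$, $D=|d_j|+2\rho$ and $\phi_*=\theta_j+13\Delta$. Then $\lambda^4/24\to V_j-\Delta$, so $(1+\epsilon)\lambda^4/24\le V_j$ for small $\epsilon$ and large $n$. Hence $\mathsf a$ is bounded below by a positive constant, and $\mathsf b\ge26\Delta-24V_jh_j\ge2\Delta$. This proves \eqref{eq:chain}.

Next let $(t',y)\in Q$, and apply Lemma \ref{lem:step} from time $t_N=t-h_0$ with
\[
\mu=\mu_N,\quad\mu'=\delta_y,\quad\theta=\theta_N,\quad\theta'=\theta_*,\quad\phi_*=\theta_*+M,\quad\epsilon=1,\quad m=M/\Delta.
\]
Here $h\in[h_0/2,2h_0]$ and $D\le2h_0$. By the choice of $h_0$, we have $\mathsf a\ge\Delta$ and $\mathsf b\ge2M-\Delta\ge M+1$. Consequently, uniformly over $Q$,
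\[
\dP\Big(\eqref{eq:chain}\text{ holds and }v(t',y)\le e^{-n\theta_*}\Big)\le Ce^{-Mn}.
\]
Take a grid in $Q$ with mesh $2^{-9}e^{-8(C_1+\theta_*)n}$. It has at most $Ce^{(M-2)n}$ points, so with high probability $v>e^{-n\theta_*}$ at all of them. By \eqref{eq:modulus}, we then have $v\ge\frac12e^{-n\theta_*}>e^{-n\phi}$ throughout $Q$ when $n$ is large.
\end{proof}

\section{Vanishing outside the limit shape}\label{sec:upper}

Theorem \ref{thm:main} (ii) rests on the following barrier estimate. We first derive the theorem from it, and we prove the estimate afterward.

\begin{proposition}\label{prop:barrier}
Let $T\ge1$ and $\epsilon\in(0,1/4)$. Let $U:\dR_+\to\dR_+$ satisfy, for all large $n$,
\begin{equation}\label{eq:U}
24\,U(\phi)\le G_n\big((1-2\epsilon)\phi-(T+2)\epsilon\big)^4\qquad\text{for all }\phi\ge0.
\end{equation}
Let $H:[0,T]\times\dR\to[0,\infty]$ be continuous, with $H(0,\cdot)=0$ on $\supp v_0$ for all large $n$. Suppose that the truncations $H_\phi:=H\wedge\phi$ satisfy
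\begin{equation}\label{eq:DP}
H_\phi(t,x)\le H_\phi(s,y)+\frac{(x-y)^2}{2(t-s)}+(t-s)U(\phi)
\end{equation}
for all $\phi\ge0$, $0\le s<t\le T$ and $x,y\in\dR$. Then, with high probability,
\[
v(t,x)\le\exp\big(-n[(1-\epsilon)H(t,x)-\epsilon(1+t)]\big)\qquad\text{on }[0,T]\times\dR.
\]
In particular, $v=0$ wherever $H=\infty$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main} (ii)}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main} (ii)}]
We may assume $T\ge1$. Call a speed $c$ admissible if $c>0$ or $G(0)>0$. If $G(0)=0$, then Assumption \ref{ass} (a) gives $T_\phi=\infty$ and $L_\phi(c)=\infty$ for $c<0$, while $L_\phi(0)=\lim_{c\downarrow0}L_\phi(c)$. So in every case the infimum in \eqref{eq:shape} may be taken over admissible speeds.

We claim that $B$ is covered by finitely many half-planes of the form
\begin{equation}\label{eq:half}
\{x\ge ct+L_\phi(c)+\delta_1\}\quad(c\text{ admissible}),\qquad\text{or}\qquad\{t\ge T_\phi+\delta_1\},
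\end{equation}
with $\delta_1>0$. If $L_\phi(1)=\infty$, then $L_\phi\equiv\infty$, the set $\cS_\phi$ is a strip, and the claim is clear. Otherwise, remove from $B$ the open half-planes $\{x>t+L_\phi(1)+1\}$ and $\{t>T_\phi+\delta/2\}$. What remains is a compact subset of $\{x\ge0\}$ that is disjoint from $\cS_\phi$. It is covered by the interiors of the sets \eqref{eq:half}, and hence by finitely many of them. It is thus enough to treat one half-plane, with $L_\phi(c)<\infty$ or $T_\phi<\infty$ respectively.

For small $\epsilon>0$, define
\[
U(\psi):=\frac1{24}\inf_{n\ge1/\epsilon}G_n\big((1-2\epsilon)\psi-(T+2)\epsilon\big)^4.
\]
This function is nondecreasing and satisfies \eqref{eq:U}. Let $L^U$ and $T^U$ be given by \eqref{eq:TL} with $U$ in place of $V$. Monotone functions with a continuous pointwise limit converge locally uniformly, so $U\to V$ pointwise as $\epsilon\to0$. For small $\epsilon$, we also have $U(0)\ge V(0)/2$, and $U(\psi)\ge K^{-4}V(\psi/2)$ for $\psi\ge4$. Dominated convergence now shows that
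\begin{equation}\label{eq:conv}
L^U_\psi(c)\to L_\psi(c),\qquad T^U_\psi\to T_\psi\qquad(\epsilon\to0),
\end{equation}
for $\psi\in(0,\infty]$ and admissible $c$, whenever the limit is finite.

Consider the first type of half-plane. Let $\Psi$ be the inverse of $\psi\mapsto L^U_\psi(c)$, extended by $0$ on $(-\infty,0]$ and by $\infty$ on $[L^U_\infty(c),\infty)$. Take the traveling wave
\[
H(t,x)=\Psi(x-ct-\delta_1/2).
\]
By Assumption \ref{ass} (c), $H(0,\cdot)$ vanishes on $\supp v_0$ for large $n$. For each $\psi\ge0$, the function $\Psi\wedge\psi$ is nondecreasing and has Lipschitz constant at most $\fp(c,U(\psi))$. Hence \eqref{eq:DP} follows from \eqref{eq:young}, and Proposition \ref{prop:barrier} applies.

If $\phi=\infty$, then \eqref{eq:conv} shows that $H=\infty$ on the half-plane when $\epsilon$ is small. If $\phi<\infty$, choose $\phi'>\phi$ with $L_{\phi'}(c)<L_\phi(c)+\delta_1/2$. For small $\epsilon$, we have $H\ge\phi'$ on the half-plane and $(1-\epsilon)\phi'-\epsilon(1+T)\ge\phi$. In both cases the proposition gives $v\le e^{-n\phi}$ there.

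For the second type of half-plane, $T_\phi<\infty$ forces $G(0)>0$. Let $H=H(t)$ be the inverse of $\psi\mapsto T^U_\psi$, extended by $\infty$. Then $H\wedge\psi$ has Lipschitz constant at most $U(\psi)$, so \eqref{eq:DP} holds. We conclude in the same way.
\end{proof}

\subsection{Proof of Proposition \ref{prop:barrier}}

The next lemma converts integral bounds into uniform ones. Its proof is a weighted version of the factorization method of \cite{DKZ}.

\begin{lemma}\label{lem:max}
Let $\kappa\in(0,1)$ and $k\ge0$. Let $w>0$ be bounded and continuous on $[0,T]\times\dR$, with
\begin{equation}\label{eq:weight}
w(t,x)\le w(s,y)\exp\Big(k(t-s)+(1-\kappa)\frac{n(x-y)^2}{2(t-s)}\Big)\qquad(s<t).
\end{equation}
There is $C=C(\kappa,T)$ such that, for every stopping time $\tau\le T$,
\[
\dE\sup_{t\le\tau,\,x\in\dR}(wv)^8\le C\|w(0,\cdot)v_0\|_\infty^8+Cn^3\int_0^T\!\!\int_\dR\dE\big[k^8(wv)^8+(w\sigma(v))^8;\ t<\tau\big]dx\,dt.
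\]
\end{lemma}

\begin{proof}
Put $\tilde q_t=e^{-kt}q_t$. Condition \eqref{eq:weight} says that
\begin{equation}\label{eq:kernel}
w(t,x)\,\tilde q_{t-s}(x-y)\le\kappa^{-1/2}\,w(s,y)\,q_{(t-s)/\kappa}(x-y).
\end{equation}
For $t\le\tau$, the mild form of \eqref{eq:v} with killing rate $k$ and stochastic Fubini give
\[
v_t=\tilde q_t*v_0+k\int_0^t\tilde q_{t-s}*v_s\,ds+\frac{\sin(\pi/5)}{\pi}\int_0^t(t-s)^{-4/5}\,\tilde q_{t-s}*Y_s\,ds,
\]
where
\[
Y_s(y)=\int_0^s\!\!\int_\dR(s-r)^{-1/5}\,\tilde q_{s-r}(y-z)\,\sigma(v(r,z))\1_{r<\tau}\,W(dr\,dz).
\]
We have $\|q_{r/\kappa}\|_{8/7}\le C(n/r)^{1/16}$ and $\frac87(\frac45+\frac1{16})<1$. By \eqref{eq:kernel} and H\"older's inequality,
\[
\sup_{t\le\tau,\,x}wv\le C\|w(0,\cdot)v_0\|_\infty+Cn^{1/16}\big(k\|wv\1_{t<\tau}\|_8+\|wY\|_8\big),
\]
where the $L^8$ norms are taken over $[0,T]\times\dR$. The kernel $r^{-2/5}q_{r/\kappa}(z)^2$ has integral at most $C\sqrt n$ over that set. The Burkholder--Davis--Gundy inequality, \eqref{eq:kernel} and Young's inequality therefore give $\dE\|wY\|_8^8\le Cn^2\,\dE\|w\sigma(v)\1_{t<\tau}\|_8^8$.
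\end{proof}

In particular,
\begin{equation}\label{eq:bounded}
\sup_{[0,T]\times\dR}v<\infty\qquad\text{almost surely.}
\end{equation}
To see this, take $w=1$, $k=0$ and $\tau=T$. We have $\sigma(v)^8\le C(v+v^8)$ and $\dE v^8\le(\dE v)^{1/2}(\dE v^{15})^{1/2}$. The resulting bound is integrable in $x$, because $\dE v$ has Gaussian decay.

\begin{proof}[\textbf{Proof of Proposition \ref{prop:barrier}}]
Put $\kappa=\epsilon/2$ and $\eta=\epsilon^2/100$. For $\phi<0$, set $U(\phi)=0$. Then $H_\phi\equiv\phi$ for such $\phi$, so \eqref{eq:DP} holds for all $\phi\in\dR$. Define
\[
b_\phi:=\exp\big(-n[(1-\epsilon)H_\phi-\epsilon(1+t)]\big),\qquad E_\phi:=\{v\le b_\phi\text{ on }[0,T]\times\dR\}.
\]
We will show that $E_\phi$ implies $E_{\phi+\Delta}$ with very high probability, for a fixed small $\Delta$.

Fix $\phi\in\dR$, and write $\ell=1+|\phi|$ and $U=U(\phi)$. \emph{All constants below, and the meaning of ``large $n$'', are independent of $\phi$.} Let
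\[
\tau:=T\wedge\inf\{t:\ v(t,x)>b_\phi(t,x)\text{ for some }x\},\qquad w:=b_\phi^{-1}e^{-n\kappa(\phi-H_\phi)}.
\]
Then $n^{-1}\log w=(1-\kappa)H_\phi-\kappa\phi-\epsilon(1+t)$, so $w\le e^{n\ell}$. By \eqref{eq:DP},
\begin{equation}\label{eq:w}
w(t,x)\le w(s,y)\exp\Big(n(t-s)\big[(1-\kappa)U-\epsilon\big]+(1-\kappa)\frac{n(x-y)^2}{2(t-s)}\Big).
\end{equation}
Thus \eqref{eq:weight} holds with $k=nU$. The definition of $\tau$ and the bound $v_0\le e^{n\kappa}$ give
\begin{equation}\label{eq:wv}
wv\le e^{-n\kappa(\phi-H_\phi)}\le1\quad\text{before time }\tau,\qquad\|w(0,\cdot)v_0\|_\infty\le e^{-n\kappa\ell}.
\end{equation}

\medskip\noindent\emph{Step 1: a pointwise estimate.} We claim that
\begin{equation}\label{eq:point}
\dE[w(t,x)v(t,x);\ t<\tau]\le Ce^{-c_1n\ell}\qquad\text{for all }(t,x)\in[0,T]\times\dR.
\end{equation}
Let $h=\eta\ell/(1+U)$. If $\phi<0$ or $t\le h$, then $tU\le\eta\ell$. In this case \eqref{eq:kernel} and \eqref{eq:wv} yield
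\[
w(t,x)\,\dE v(t,x)=w(t,x)\,q_t*v_0(x)\le\kappa^{-1/2}e^{ntU}e^{-n\kappa\ell}\le Ce^{-n(\kappa-\eta)\ell}.
\]

Now let $\phi\ge0$ and $t>h$. Apply Lemma \ref{lem:dual} with
\[
\lambda=(24U)^{1/4},\qquad s=t-h,\qquad\mu=\delta_x,\qquad F(y)=1-e^{-w(t,x)y}.
\]
Since $wv\le1$ before $\tau$, the left side of \eqref{eq:point} is at most $2\,\dE[F(v(t,x));t<\tau]$.

To bound the first term in the lemma, note that on $\{s<\tau\}$, \eqref{eq:w} and \eqref{eq:wv} give
\[
w(t,x)\langle v_s,Z_h\rangle\le e^{nh[(1-\kappa)U-\epsilon]}\int_\dR Z_h(x,y)e^{(1-\kappa)n(x-y)^2/2h}\,dy.
\]
Use $1-e^{-y}\le y^\nu$ and Lemma \ref{lem:PAM} (ii). As $\lambda^4/24=U$, the first term is at most
\[
C\exp\big(-\nu nh(\kappa U/2+\epsilon)\big)\le C\exp(-\nu\kappa\eta\,n\ell/2).
\]

In the second term $F''\le0$, so only points $(r,y)$ with $\sigma(v)<\lambda v$ contribute positively. If $r<\tau$ and $H_\phi(r,y)\ge\phi-\epsilon\ell$, then
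\[
v(r,y)\le b_\phi(r,y)\le\exp\big(-n[(1-2\epsilon)\phi-(T+2)\epsilon]\big).
\]
At such a point, \eqref{eq:U} and monotonicity of $G_n$ give $\sigma(v)\ge\lambda v$. Hence every contributing point has $H_\phi(r,y)<\phi-\epsilon\ell$. By \eqref{eq:w} and \eqref{eq:wv}, it satisfies
\[
w(t,x)^2v(r,y)^2\le e^{-\epsilon^2n\ell}\,e^{2nhU}\,e^{(1-\kappa)n(x-y)^2/(t-r)}.
\]
Also, $|F''|\le w(t,x)^2$, and $\dE Z_{t-r}(x,y)^2\le Cq_{t-r}(x-y)^2e^{24nhU}$ by (P1) and (P2). The second term is therefore at most
\[
C\lambda^2e^{-\epsilon^2n\ell+26nhU}\int_0^h\sqrt{n/r}\,dr\le C\sqrt{n\ell}\,e^{-(\epsilon^2-26\eta)n\ell}\le Ce^{-\epsilon^2n\ell/2}.
\]
This proves \eqref{eq:point}.

\medskip\noindent\emph{Step 2: a uniform estimate.} For large $n$, the support of $v_0$ lies in $I=[-n^K,1]$. If $d=\operatorname{dist}(x,I)$ satisfies $d^2\ge12T\ell$, then
\[
w(t,x)\,\dE v(t,x)\le e^{2n\ell}e^{-nd^2/2T}\le e^{-n\ell}e^{-nd^2/4T}.
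\]
Using \eqref{eq:point} for the remaining $x$, and decreasing $c_1$ so that $c_1\le1$, we get
\[
\int_0^T\!\!\int_\dR\dE[wv;\ t<\tau]\,dx\,dt\le C(n^K+\sqrt\ell)\,e^{-c_1n\ell}.
\]
Before $\tau$ we have $wv\le1$. Together with \eqref{eq:growth} and $w^{K/n}\le e^{K\ell}$, this gives $w\sigma(v)\le Ke^{K\ell}(wv)^{1/2}$. Moreover, $k=nU\le nK^4e^{4K\ell}$ by \eqref{eq:U}. Lemma \ref{lem:max} and \eqref{eq:wv} now show that, for large $n$,
\begin{equation}\label{eq:sup}
\dE\sup_{t\le\tau,\,x\in\dR}(wv)^8\le Ce^{-8n\kappa\ell}+Cn^Ce^{C\ell}e^{-c_1n\ell}\le e^{-c_2n\ell}.
\end{equation}

\medskip\noindent\emph{Step 3: induction on the level.} Put $\Delta=c_2/16$. By \eqref{eq:sup} and Markov's inequality, outside an event of probability $e^{-c_2n\ell/2}$ we have $wv\le e^{-n\Delta}$ up to time $\tau$. Suppose that this bound and $E_\phi$ both hold, so that $\tau=T$. At points where $H\ge\phi$, we have $w=b_\phi^{-1}$, and thus $v\le e^{-n\Delta}b_\phi\le b_{\phi+\Delta}$. At points where $H<\phi$, we have $v\le b_\phi=b_{\phi+\Delta}$. Therefore
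\[
\dP(E_\phi\setminus E_{\phi+\Delta})\le e^{-c_2n(1+|\phi|)/2}\qquad\text{for every }\phi\in\dR.
\]
By \eqref{eq:bounded}, $\dP(E_\phi)\to1$ as $\phi\to-\infty$. Summing over $\phi\in\Delta\mathbb Z$, we conclude that with high probability all the events $E_{j\Delta}$, $j\in\mathbb Z$, occur. Letting $j\to\infty$ completes the proof.
\end{proof}

\section{Power and logarithmic nonlinearities}\label{sec:appl}

We will use the fact that a nonnegative solution that vanishes identically at some time stays zero. This holds because its conditional mean solves the heat equation.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:power}}]
Take $n=1/(1-\gamma)$. Then $G_n(\phi)=e^\phi$, and Assumption \ref{ass} holds both for $u_\gamma$ and for its reflection in $x$. We have $V(\psi)=e^{4\psi}/24$, so $T_\infty=6$.

To compute $L_\infty(c)$, change variables to $\fp=\fp(c,V(\psi))$. The identity $2V=\fp(\fp-2c)$ gives $4\,d\psi=(\fp^{-1}+(\fp-2c)^{-1})\,d\fp$. Write $c=\sinh\theta/\sqrt{12}$. At $\psi=0$ we then have $\fp_0=e^\theta/\sqrt{12}$ and $\fp_0-2c=e^{-\theta}/\sqrt{12}$. Hence
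\[
L_\infty(c)=\frac1{4\fp_0}+\frac1{8c}\log\frac{\fp_0}{\fp_0-2c}=\frac{\sqrt3}2\Big(e^{-\theta}+\frac\theta{\sinh\theta}\Big),
\]
with the value $\sqrt3$ at $c=0$. Adding $ct=\frac{\sqrt3}2\cdot\frac t3\sinh\theta$ shows that $\cS_\infty=\cS$.

By Lemma \ref{lem:ellipses}, $\cS$ is a compact convex set with nonempty interior, duration $6$ and radius $\sqrt3$. It is therefore approximated in the Hausdorff metric by compact subsets of its interior. All the assertions now follow from Theorem \ref{thm:main} with $\phi=\infty$ and $T=7$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:log}}]
Write $g(u)=\sigma(u)/u$.

(i) For integers $n$, put $u_n(t,x)=u(n^{-4\alpha}t,n^{-2\alpha}x)$. This solves \eqref{eq:SHE} with $\sigma_n=n^{-\alpha}\sigma$, and
\[
G_n(\phi)=n^{-\alpha}g(e^{-n\phi})\longrightarrow\phi_+^\alpha.
\]
For large $n$, we have $G_n(\phi)\le C(1+\phi_+)^\alpha$ for all $\phi$ and $G_n(\phi)\ge\phi^\alpha/2$ for $\phi\ge1$. Thus parts (a) and (b) of Assumption \ref{ass} hold. Part (c) follows from \eqref{eq:edge}.

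Here $T_\infty=\infty$, and $L_\infty(c)=\infty$ for $c\le0$. For $c>0$, substitute $\psi=(12c^2)^{1/(4\alpha)}s$ and integrate by parts. This gives
\[
L_\infty(c)=\frac{(12c^2)^{1/(4\alpha)}}{c}\int_0^\infty\frac{\sqrt{1+s^{4\alpha}}-1}{s^{4\alpha}}\,ds
=\frac{12^{1/(4\alpha)}}{2(4\alpha-1)}\,\mathrm B\Big(\frac1{4\alpha},\frac12-\frac1{4\alpha}\Big)\,c^{-1+1/(2\alpha)}.
\]
Minimizing $ct+L_\infty(c)$ over $c$, we find $\cS_\infty=\{t\ge0,\ |x|\le c_\alpha t^\beta\}$.

Fix $\delta\in(0,c_\alpha)$, and choose $\delta'\in(0,\delta)$ with $c_\alpha(1+\delta')^\beta<c_\alpha+\delta$. By Theorem \ref{thm:main} and the Borel--Cantelli lemma, almost surely, for all large $n$,
\[
\big|n^{2\alpha-1}R(n^{1-4\alpha}t)-c_\alpha\big|\le\delta\qquad\text{for all }t\in[1,1+\delta'].
\]
The intervals $[n^{1-4\alpha},(1+\delta')n^{1-4\alpha}]$ with $n$ large cover a punctured right neighborhood of $0$, and $(n^{1-4\alpha})^\beta=n^{1-2\alpha}$. Letting $\delta\downarrow0$ proves (i).

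(ii) Take $n=\log(1/\varepsilon)$ and $u_n(t,x)=\varepsilon^{-1}u(n^{-4\alpha}t,n^{-2\alpha}x)$. Now
\[
G_n(\phi)=n^{-\alpha}g(e^{-n(1+\phi)})\longrightarrow(1+\phi)_+^\alpha,
\]
and Assumption \ref{ass} holds as in (i). Theorem \ref{thm:main} and Lemma \ref{lem:ellipses} give, in probability,
\[
n^{4\alpha-1}\zeta\to T_\infty=\frac{24}{4\alpha-1},\qquad n^{2\alpha-1}\sup_{t\ge0}R(t)\to L_\infty(0)=\frac{\sqrt{12}}{2\alpha-1}.
\]
These are the stated asymptotics, because $\int_0^\varepsilon g(u)^{-j}\,du/u\sim n^{1-j\alpha}/(j\alpha-1)$ for $j=2,4$.
\end{proof}

\end{document}
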